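\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Foliated cycles without small divisors]{Foliated Cycles without Small Divisors on Rational and K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the blow-up of the projective plane at any nine points of a smooth cubic. We prove that the anticanonical bundle of $X$ has a smooth metric with semipositive curvature. This answers a question of Demailly, Peternell and Schneider. We also determine all configurations of nine distinct points for which such a metric exists.

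By the same method we prove that every K3 surface contains a compact real-analytic Levi-flat hypersurface and carries a smooth foliated cycle.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic line bundle is \textit{semipositive} if it has a smooth Hermitian metric with semipositive curvature. It is \textit{unitary flat} if it can be defined by locally constant transition functions of modulus one. Semipositive bundles are nef, but the converse is false. The classical test case is the blow-up $X$ of $\pr^2$ at nine points of a smooth cubic. The strict transform $C$ of the cubic is an anticanonical divisor with $C^2=0$, so $-K_X$ is nef. Whether $-K_X$ is always semipositive is a question going back to Demailly--Peternell--Schneider \cite{DPS}, see also \cite{brunella}. By Yau's theorem it amounts to asking whether $X$ has a K\"ahler metric with semipositive Ricci curvature.

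The known answers depend on the arithmetic of the normal bundle $N_C\in \mathrm{Pic}^0(C)$. If $N_C$ is torsion then $X$ is an elliptic surface and $-K_X$ is semipositive. Brunella \cite{brunella} proved semipositivity when $N_C$ is Diophantine, using the linearization theorems of Arnol'd \cite{arnold} and Ueda \cite{ueda}. Koike \cite{koike-nodes} treated cycles of rational curves under a similar condition, and showed that semipositivity fails when their normal bundle is not unitary flat. He also proved that, for smooth $C$, semipositivity forces $\mathcal O(C)$ to be unitary flat near $C$, see \cite{koike-foliation}. For an elliptic curve in an arbitrary surface this last property can fail when $N_C$ is of Liouville type \cite{ueda}. To our knowledge, the Liouville case of the nine-point problem has remained open.

We show that no arithmetic condition is needed.

\begin{theorem} \label{thm:main}
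Let $X$ be the blow-up of $\pr^2$ at nine distinct points and let $C\in|-K_X|$. Then $-K_X$ is semipositive if and only if its restriction to $C$ is unitary flat. In that case the metric can be chosen flat near $C$.

In particular, $-K_X$ is semipositive whenever the nine points lie on a smooth cubic.
\end{theorem}

\begin{corollary} \label{cor:stein}
If $C$ is smooth then $X\setminus C$ is not Stein. If moreover $N_C$ is not torsion, every holomorphic function on $X\setminus C$ is constant.
\end{corollary}

Small divisors have also limited the construction of Levi-flat hypersurfaces in K3 surfaces. Koike--Uehara \cite{KU1,KU2} obtained examples by gluing two Diophantine nine-point blow-ups, and Lequen \cite{lequen} deduced that almost every K3 surface contains such a hypersurface. Our method applies to all K3 surfaces, for instance to every smooth quartic in $\pr^3$.

\begin{theorem} \label{thm:K3}
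Every complex K3 surface $X$ has a non-empty open subset admitting a proper pluriharmonic submersion onto an interval. The level sets are compact real-analytic Levi-flat hypersurfaces whose leaves are uniformized by $\C$, and they direct a non-zero smooth foliated cycle on $X$. If $X$ has no elliptic fibration, each leaf is dense in its hypersurface.
\end{theorem}

A related result appears in Kaufmann's paper \cite{kaufmann}. Using the normal dilations of Dinh--Sibony \cite{DS} and following the plaques as graphs, he shows that a diffuse foliated cycle of a Lipschitz lamination has zero self-intersection (see \cite{HM} for real foliations). He then uses this vanishing to exclude foliated cycles or to identify their classes. The same vanishing appears when we \textit{construct} foliated cycles, and we only need it for smooth ones, where it is immediate.

After dilation in the direction normal to $C$, the surface is close to a model which carries a foliated cycle. We look for the true leaves as graphs over the leaves of the model. The intersection of the model cycle with any displaced copy of itself is zero, and this gives an $L^2$ estimate that is independent of the holonomy. The estimate only applies to equations in divergence form. The second ingredient is that our equation has this form, because complex curves are the real surfaces on which a closed form, the holomorphic $2$-form, vanishes. A contraction argument then produces the leaves. It is modelled on the solution of the Beltrami equation by the Beurling transform \cite{ahlfors}. Finally, the vanishing self-intersection of the new cycle identifies its class with a multiple of $c_1(X)$. For Theorem \ref{thm:K3} we also use Verbitsky's work on orbits of periods \cite{verbitsky}. The idea of spreading Levi-flat hypersurfaces by the monodromy action is taken from \cite{lequen}.

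Section \ref{sec:prelim} introduces the models. The $L^2$ estimate is the subject of Section \ref{sec:estimate}. In Section \ref{sec:proof} we prove a local stability result and deduce Theorem \ref{thm:main}. Corollary \ref{cor:stein} and Theorem \ref{thm:K3} are proved in Section \ref{sec:applications}.

\section{Preliminaries} \label{sec:prelim}

\subsection{Model collars}

Fix an integer $n$ and write $\zeta=\rho+i\theta$. For $0<r\le\infty$ let $V_r$ be the quotient of $(\R/\Z)^2\times\{|\rho|<r\}$ by the relation
$$(x,y,\zeta+2\pi i)\sim(x+ny,y,\zeta).$$
The level sets $M_\rho$ of $\rho$ are compact $3$-manifolds. We write $\langle f\rangle$ for the mean of $f$ on $M_0$ with respect to $dx\,dy\,d\theta$. The $\mathcal C^k$ norms and the Sobolev $H^k$ norms on $V_r$ are defined by the global frame
\begin{equation}\label{eq:frame}
\del_x,\qquad \del_y-\frac{n\theta}{2\pi}\,\del_x,\qquad \del_\rho,\qquad \del_\theta.
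\end{equation}

A \textit{model} on $V_r$ consists of a vector $\kappa=(\kappa_1,\kappa_2)\in\R^2$ and a holomorphic function $\tau(\zeta)$ with $\im\tau>0$ and $\tau(\zeta+2\pi i)=\tau(\zeta)+n$. We require it to be of one of the following types.
\begin{itemize}
\item Type I: $\tau$ is constant, so that $n=0$.
\item Type II: $\kappa_1=0$.
\end{itemize}
The model is \textit{bounded by $m$} if $|\kappa|$, $|\tau'|$ and $1/\im\tau$ are at most $m$, and also $|\tau|\le m$ in type I. The forms
$$\omega_1=dx+\tau\,dy,\qquad \omega_2=d\zeta-i(\kappa_1dx+\kappa_2dy),\qquad \Omega_0=\omega_1\wedge\omega_2$$
are globally defined. We have $\omega_2=d\xi$ and $\Omega_0=dz\wedge d\xi$ for the multivalued functions
\begin{equation}\label{eq:coordinates}
z=x+\int_{-y}^0\tau(\zeta+i\kappa_2s)\,ds,\qquad \xi=\zeta-i(\kappa_1x+\kappa_2y).
\end{equation}
These define the complex structure of the model. Its \textit{leaves} are the curves on which $\xi$ is constant. They lie in the hypersurfaces $M_\rho$ and are uniformized by $z\in\C$. They are compact if $\kappa\in2\pi\Q^2$, and dense in $M_\rho$ otherwise. When $\kappa=0$ the model is the elliptic fibration over an annulus with fibers $\C/(\Z+\tau\Z)$.

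The leaves are tangent to the vector fields
$$\del_1=\del_x+\kappa_1\del_\theta,\qquad \del_2=\del_y+\kappa_2\del_\theta,\qquad L=\del_2-\tau\del_1.$$
Along the leaves the pair $(\del_1,L)$ is dual to $(\omega_1,dy)$, so it is globally defined. In both types $\del_1\tau=0$, hence $[\del_1,L]=0$.

\subsection{Flat collars and foliated cycles}

\begin{definition}
A \textit{flat collar} in a complex surface $X$ is an open set $U$ together with a $\mathcal C^1$ diffeomorphism from a model $V_r$ onto $U$ which turns the branches of $\xi$ into holomorphic functions on $X$.
\end{definition}

Recall that a foliated cycle is a positive closed current which is locally an average of currents of integration along the plaques of a lamination.

\begin{lemma}\label{lemma:collar}
On a flat collar, $\re\xi$ is a proper pluriharmonic submersion onto an interval. Its level sets are compact real-analytic Levi-flat hypersurfaces with leaves uniformized by $\C$. The leaves are all compact or all dense in their level sets. They direct a non-zero smooth foliated cycle $T$ with compact support in the collar, and $T\wedge T=0$.
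\end{lemma}

\begin{proof}
We have $\re\xi=\rho$, and the leaves are those of the model. As $M_\rho$ is compact, the conformal structure induced on a leaf by $X$ has bounded dilatation with respect to that of the model. So the universal cover of the leaf is still $\C$. For the cycle take $T=\chi(\rho)\,i\,d\xi\wedge d\bar\xi$, where $\chi\geq0$ is a bump function.
\end{proof}

\subsection{Admissible embeddings}\label{sec:admissible}

We call a smooth open embedding $\Phi:V_r\to X$ \textit{admissible} if it is holomorphic in $\zeta$ for fixed $(x,y)$. If $\Omega$ is a holomorphic $2$-form on its image, then
\begin{equation}\label{eq:ABD}
\Phi^*\Omega=(A\,\omega_1+B\,dy)\wedge\omega_2+D\,dx\wedge dy,
\end{equation}
where $A,B,D$ are smooth functions on $V_r$ that are holomorphic in $\zeta$. In the coordinates $(x,y,\xi)$ the first two partial derivatives are $\del_1$ and $\del_2$. Hence the equation $d\Omega=0$ reads
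\begin{equation}\label{eq:closed}
\del_\zeta D=\del_2A-\del_1(\tau A+B)=LA-\del_1B.
\end{equation}

All our admissible embeddings come from the following interpolation. Cut the circle of the variable $y$ at finitely many points $y_j$, indexed cyclically. Suppose that we have maps $\phi_j$ into $X$, holomorphic for the model structure, defined near the pieces $\{y_j\le y\le y_{j+1}\}$. On each piece $(z,\xi)$ is well defined up to translations. Assume that near $\{y=y_j\}$ we have $\phi_j=\phi_{j-1}\circ(\id+f_j)$ in these coordinates, with $f_j$ small. Choose a function $\chi_j(y)$ which goes from $0$ to $1$ within this overlap. Put
\begin{equation}\label{eq:interpolation}
\Phi=\phi_{j-1}\circ(\id+\chi_j(y)f_j)
\end{equation}
on the overlap, and $\Phi=\phi_j$ on the rest of the $j$-th piece. The map $\Phi$ is holomorphic in $\zeta$, because $z$ and $\xi$ are and $\chi_j$ does not depend on $\zeta$.

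\section{Self-intersection and small divisors}\label{sec:estimate}

In this section we fix a model on $V_{3r}$ which is bounded by $m$. Constants depend only on $r$, $n$ and $m$. The equation $L\phi=Q$ involves small divisors, so $\phi$ cannot be estimated in terms of $Q$. We show that $\del_1\phi$ can.

\subsection{The intersection identity}

\begin{lemma}\label{lemma:intersection}
Every smooth function $\phi:M_\rho\to\C$ satisfies $\|\del_1\phi\|_{L^2}\le m\|L\phi\|_{L^2}$.
\end{lemma}

\begin{proof}
The closed form $\im\omega_2$ defines a diffuse foliated cycle $T_\rho$ on $M_\rho$, by the formula $\langle T_\rho,\gamma\rangle=\int_{M_\rho}\gamma\wedge\im\omega_2$. The integral of these cycles over $\rho$ is the closed form $\Theta=\frac i2\omega_2\wedge\overline{\omega}_2$ on $V_\infty$. It vanishes on the leaves, so the intersection number $\langle T_\rho,\Theta\rangle$ is zero.

Displace $T_\rho$ by the map $\Psi(x,y,\zeta)=(x,y,\zeta+\phi)$ from $M_\rho$ to $V_\infty$. This map is homotopic to the inclusion, so the intersection number remains zero:
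$$0=\langle \Psi_*T_\rho,\Theta\rangle=\int_{M_\rho}\frac i2\,d\phi\wedge d\bar\phi\wedge\im\omega_2=\int_{M_\rho}\im\big(\del_2\phi\,\overline{\del_1\phi}\big)\,dx\,dy\,d\theta.$$
Substituting $\del_2=L+\tau\del_1$ gives
$$\int_{M_\rho}\im\tau\,|\del_1\phi|^2=-\im\int_{M_\rho}L\phi\,\overline{\del_1\phi}.$$
We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A Beurling transform along the leaves}

Let $\mathcal A$ be the space of functions in $H^4(V_r)$ which are holomorphic in $\zeta$, with the $H^4$ norm $\|\cdot\|$. Since $V_r$ has real dimension four, $\mathcal A$ embeds continuously in $\mathcal C^1(\overline V_r)$ and $\|uv\|\le c\|u\|\|v\|$.

\begin{proposition}\label{prop:beurling}
There is a linear operator $\mathcal B:\mathcal A\to\mathcal A$ with $L\mathcal B=\del_1$ whose norm is bounded in terms of $r$, $n$ and $m$.
\end{proposition}

\begin{proof}
For $\eta\in\R$ let $\mathcal P_\eta$ be the space of $Q\in\mathcal C^\infty(\overline V_r)$ with $\del_1Q=i\eta Q$. These spaces are orthogonal in $L^2$. The flow of $\del_1$ lies in a compact torus acting smoothly on $\overline V_r$, namely the translations of $(x,\theta)$ in type I and of $x$ in type II. By Fej\'er summation, the algebraic sum $\mathcal P=\bigoplus\mathcal P_\eta$ is dense in every $H^k(V_r)$.

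We claim that $L$ is bijective on $\mathcal P_\eta$ for $\eta\neq0$. On the universal cover, the equation $L\phi=Q$ is the ordinary differential equation $\del_2\phi=i\eta\tau\phi+Q$ along the flow $\varphi_s$ of $\del_2$. Since $\im\tau\geq1/m$, it has a unique bounded solution. For $\eta>0$ this solution is
$$\phi=\int_{-\infty}^0\exp\Big(i\eta\int_s^0\tau\circ\varphi_t\,dt\Big)\,Q\circ\varphi_s\,ds,$$
and for $\eta<0$ one integrates from $+\infty$. The exponential decays exponentially in $|s|$, while differentiating the integrand only creates factors of polynomial growth. So $\phi$ is smooth, and $\del_1\phi=i\eta\phi$. By uniqueness it descends to $\overline V_r$. This proves the claim.

For $Q=\sum Q_\eta\in\mathcal P$ put
$$\mathcal BQ=\del_1\sum_{\eta\neq0}L^{-1}Q_\eta.$$
This is the only element $P$ of $\bigoplus_{\eta\ne0}\mathcal P_\eta$ with $LP=\del_1Q$. Lemma \ref{lemma:intersection}, integrated over $\rho$, gives
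$$\|\mathcal BQ\|_{L^2}\le m\|Q-Q_0\|_{L^2}\le m\|Q\|_{L^2}.$$

Each field $Y$ in \eqref{eq:frame} commutes with $\del_1$ and satisfies $[Y,L]=g_Y\del_1$, where $g_Y$ is respectively $0$, $n\kappa_2/2\pi$, $-\tau'$ and $-i\tau'$. We have $\del_1g_Y=0$, and by Cauchy's formula the derivatives of $g_Y$ are bounded on $V_r$. The characterization of $\mathcal B$ yields
\begin{equation}\label{eq:commutator}
Y\mathcal BQ=\mathcal B\,(YQ-g_Y\,\mathcal BQ).
\end{equation}
By induction on $k$, the operator $\mathcal B$ extends to a bounded operator on $H^k(V_r)$. Identity \eqref{eq:commutator} also shows that $\mathcal B$ commutes with $\del_\rho+i\del_\theta$. Hence it preserves $\mathcal A$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first show that a surface whose holomorphic $2$-form is close to that of a model contains a flat collar. We then reach this situation by dilating a neighborhood of the cubic.

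\subsection{Local result}

In a model of type II, consider the $2$-tori $F=\{\zeta=0\}$ and $G=\{y=0,\ \rho=0\}$.

\begin{proposition}\label{prop:local}
Given $r$, $n$ and $m$, there is $\varepsilon>0$ with the following property. Consider a model on $V_{3r}$ bounded by $m$, an admissible embedding $\Phi:V_{3r}\to X$ and a holomorphic $2$-form $\Omega$ on its image. Assume that the functions $A-1$, $B$ and $D$ of \eqref{eq:ABD} have $\mathcal C^4$ norm at most $\varepsilon$. In type II assume also that
\begin{equation}\label{eq:periods}
\int_F\Phi^*\Omega\ \in\ \R\cdot\int_G\Phi^*\Omega.
\end{equation}
Then the image of $\Phi$ contains a flat collar.
\end{proposition}

The proof rests on two lemmas. Implicit constants depend only on $r$, $n$ and $m$.

\begin{lemma}\label{lemma:primitive}
After changing $\kappa$ by $O(\varepsilon)$, without changing the type, we have $D=La-\del_1b$ on $V_r$ for some $a,b\in\mathcal A$ of norm $O(\varepsilon)$.
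\end{lemma}

\begin{proof}
Replacing $\kappa$ by $\kappa+\kappa'$ does not affect the admissibility of $\Phi$ or the functions $A$ and $B$. It replaces $D$ by
$$D+i\big(\kappa_2'A-\kappa_1'(\tau A+B)\big).$$
We first arrange that $\langle D\rangle=0$. In type I, the real linear map $\kappa'\mapsto\kappa_2'\langle A\rangle-\kappa_1'\langle\tau A+B\rangle$ is close to the isomorphism $\kappa'\mapsto\kappa'_2-\tau\kappa'_1$ from $\R^2$ to $\C$. So a suitable $\kappa'=O(\varepsilon)$ exists. In type II, averaging over the tori in $M_0$ parallel to $F$ and to $G$ gives
\begin{equation}\label{eq:FG}
\int_F\Phi^*\Omega=\langle D\rangle-i\kappa_2\langle A\rangle,\qquad \int_G\Phi^*\Omega=2\pi i\langle A\rangle.
\end{equation}
Thus \eqref{eq:periods} says that $\langle D\rangle\in i\R\langle A\rangle$, and we can take $\kappa_1'=0$ and $\kappa_2'=O(\varepsilon)$. In both types the new $D$ is $O(\varepsilon)$ in $\mathcal C^4$.

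In type II, Fourier expansion in $x$ shows that $D$ differs from its average in $x$ by $\del_1$ of an element of $\mathcal A$ of norm $O(\varepsilon)$. Equation \eqref{eq:closed} is preserved by averaging. So for the rest of this proof we may assume, in type II, that $A,B,D$ do not depend on $x$.

In both types the three functions are now $2\pi i$-periodic in $\zeta$, and $L$ and $\del_1$ act on them with constant coefficients. Let $I$ be the operator which divides the coefficient of $e^{k\zeta}$ by $k$ for $k\neq0$ and kills the term $k=0$. By \eqref{eq:closed},
$$D=D^0+L\,I(A-1)-\del_1IB,$$
where $D^0$ is independent of $\zeta$ and has mean zero. On such functions $L$ acts as $\del_y-\tau\del_x$ in type I and as $\del_y$ in type II. Its symbol on the non-constant modes has modulus at least $2\pi\min(1,1/m)$. Hence $D^0=La^0$ with $\|a^0\|=O(\varepsilon)$.
\end{proof}

For a small $u\in\mathcal A$ define $\Psi_u(x,y,\zeta)=(x,y,\zeta+u)$. Omitting the variables $x$ and $y$, put
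\begin{align*}
\mathsf A(u)&=\int_0^uA(\zeta+s)\,ds,\\
\mathsf R(u)&=\int_0^u\Big(B(\zeta+s)+\big(\tau(\zeta+s)-\tau(\zeta)\big)A(\zeta+s)\Big)ds.
\end{align*}
These are globally defined functions on $V_r$. The next lemma gives the divergence form mentioned in the introduction.

\begin{lemma}\label{lemma:conservation}
The restriction of $\Psi_u^*\Phi^*\Omega$ to the leaves of the model is
$$\big(L\mathsf A(u)-\del_1\mathsf R(u)+D\big)\,dx\wedge dy.$$
\end{lemma}

\begin{proof}
Put $B'=\tau A+B$. Along a leaf we have $\Psi_u^*\omega_2=du$. So the coefficient of $dx\wedge dy$ is
$$A(\zeta+u)\,\del_2u-B'(\zeta+u)\,\del_1u+D(\zeta+u).$$
By \eqref{eq:closed} we have $D(\zeta+u)=D(\zeta)+\int_0^u(\del_2A-\del_1B')(\zeta+s)\,ds$. The coefficient is therefore
$$\del_2\int_0^uA(\zeta+s)\,ds-\del_1\int_0^uB'(\zeta+s)\,ds+D(\zeta).$$
The second integral equals $\tau\mathsf A(u)+\mathsf R(u)$, and $\del_1\tau=0$.
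\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We use the model given by Lemma \ref{lemma:primitive}. By Lemma \ref{lemma:conservation}, the form $\Psi_u^*\Phi^*\Omega$ vanishes on the leaves if $L(\mathsf A(u)+a)=\del_1(\mathsf R(u)+b)$. By Proposition \ref{prop:beurling}, this holds if $u$ is a fixed point of
$$\mathcal F(u)=u-\mathsf A(u)-a+\mathcal B\big(\mathsf R(u)+b\big).$$

Expand the integrands in powers of $s$ and apply Cauchy's formula on the circle $|s|=r$. We get
$$\mathsf A(u)-u=\sum_{j\geq1}\alpha_ju^j,\qquad \mathsf R(u)=\sum_{j\geq1}\beta_ju^j,$$
with coefficients in $\mathcal A$ such that $\|\alpha_j\|=O(\varepsilon r^{-j})$, $\|\beta_1\|=O(\varepsilon)$ and $\|\beta_j\|=O(r^{-j})$. Here $\tau$ enters only through $\tau(\zeta+s)-\tau(\zeta)$, which is controlled by $\tau'$. Consequently, on a ball of small radius $\delta$ in $\mathcal A$, the map $\mathcal F$ has Lipschitz constant $O(\varepsilon+\delta)$. Moreover $\|\mathcal F(0)\|=O(\varepsilon)$. If we choose first $\delta$ and then $\varepsilon$ small enough, $\mathcal F$ is a contraction of this ball. Its fixed point $u$ has norm $O(\varepsilon)$.

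Since $u$ is small in $\mathcal C^1$, the map $\zeta\mapsto\zeta+u$ is univalent on the strip $\{|\rho|<r\}$ for every $(x,y)$. So $\Phi\circ\Psi_u$ is a $\mathcal C^1$ diffeomorphism from $V_r$ onto an open set $U\subset X$, and it is holomorphic in $\zeta$.

It remains to see that $\xi$ is holomorphic on $U$. The form $\Omega$ has no zeros because $A\neq0$. Hence a real $2$-plane on which $\Omega$ vanishes is a complex line, and so is the kernel of $d\xi$. The tangent line to a curve $\{(x,y)=\mathrm{const}\}$ is a complementary complex line, on which $d\xi=d\zeta$ is $\C$-linear. Therefore $d\xi$ is $\C$-linear and $U$ is a flat collar.
\end{proof}

\subsection{Global result}

We will use Siu's theorem that a Stein subvariety of a complex manifold has a Stein neighborhood. When the subvariety is smooth, it also has a holomorphic tubular neighborhood \cite{siu}. A rational curve with one node is regarded as a cycle of length one.

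\begin{proposition}\label{prop:dilation}
Let $C$ be a smooth elliptic curve or a cycle of rational curves in a complex surface $X$. Assume that $\mathcal O_C(C)$ is unitary flat and that near $C$ there is a meromorphic $2$-form $\Omega$ with divisor $-C$. Then $X\setminus C$ contains flat collars arbitrarily close to $C$.
\end{proposition}

\begin{proof}
\textit{Case 1: $C=\C/(\Z+\tau\Z)$.} The normal bundle minus its zero section is a model of type I on $V_\infty$. Here $w=e^\xi$ is a flat fiber coordinate and $\kappa$ is given by the monodromy. Cover $C$ by three annuli defined by arcs in the variable $y$, and take holomorphic tubular neighborhoods of them. The transition maps have the form
$$(z,w)\longmapsto\big(z+O(w),\,w(1+O(w))\big).$$
After multiplying $\Omega$ by a constant, we have $\Omega=(1+O(w))\,dz\wedge dw/w$ in each chart.

The interpolation \eqref{eq:interpolation} gives a diffeomorphism $\Phi$ from a neighborhood of the zero section onto a neighborhood of $C$, holomorphic on the fibers. Put $\Phi_\lambda(z,w)=\Phi(z,w/\lambda)$. For large $\lambda>0$ this is an admissible embedding of $V_3$, and $\Phi_\lambda^*\Omega\to\Omega_0$ with all derivatives as $\lambda\to\infty$. Proposition \ref{prop:local} applies.

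\smallskip
\textit{Case 2: $C$ is a cycle of length $n$.} In the universal cover of a regular neighborhood, $C$ lifts to a chain of rational curves $C_j$, $j\in\Z$. Choose coordinates $t_j$ on $C_j$, compatible with the deck group, such that the node $C_j\cap C_{j+1}$ is given by $t_j=0$ and $t_{j+1}=\infty$. Fix a flat generator of the conormal bundle of the chain and a large number $R$.

Near the cross $\{|t_j|\le R\}\cup\{|t_{j+1}|\geq1/R\}$ there are holomorphic coordinates $(p_j,q_j)$ with the following properties.
\begin{enumerate}
\item We have $C_j=\{q_j=0\}$ and $C_{j+1}=\{p_j=0\}$, with $p_j=t_j$ on $C_j$ and $q_j=1/t_{j+1}$ on $C_{j+1}$.
\item For some constant $c_j$, the function $w_j=c_jp_jq_j$ induces the flat generator.
\end{enumerate}
Indeed, a slightly larger open cross is a contractible Stein curve, so line bundles are trivial on it. Extending suitable generators of $\mathcal O(-C_{j+1})$ and $\mathcal O(-C_j)$ to a Stein neighborhood gives (1). The flat generator is then $g\,p_jq_j$ for a unit $g$ on the cross. Multiplying $p_j$ by $g(0,q_j)/g(0,0)$ and $q_j$ by $g(p_j,0)/g(0,0)$ gives (2), with $c_j=g(0,0)$ independent of $R$. We choose these charts compatibly with the deck group. By unitary flatness, $c_{j+n}=e^{-i\kappa_2}c_j$ for a real number $\kappa_2$.

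The residue of $\Omega$ on $C_j$ is a constant multiple of $dt_j/t_j$, with the same constant for all $j$. After normalizing $\Omega$ we thus have, in the charts and on their overlaps,
\begin{equation}\label{eq:cycle}
\begin{gathered}
\Omega=\frac{1+O(w_j)}{2\pi i}\,\frac{dp_j}{p_j}\wedge\frac{dw_j}{w_j},\\
p_{j+1}=\frac{c_jp_j}{w_j}\,(1+O(w_j)),\qquad w_{j+1}=w_j\,(1+O(w_j)).
\end{gathered}
\end{equation}
If the error terms are dropped, then $p=p_0$ and $w=w_j$ are global coordinates off the chain. The deck group is then generated by $(p,w)\mapsto(c\,w^np,\,e^{-i\kappa_2}w)$ for a constant $c\neq0$.

Now dilate by setting $p=e^{2\pi iz}$ and $w=e^\xi/\lambda$. By \eqref{eq:coordinates}, this generator corresponds to $y\mapsto y+1$ in the model of type II with parameter $\kappa_2$ and
$$\tau(\zeta)=\frac{n(\zeta-\log\lambda)}{2\pi i}+\tau_0,$$
for a suitable constant $\tau_0$ independent of $\lambda$. For large $\lambda$ these models on $V_3$ are bounded by a fixed $m$. In them $\log|p_j|=(j-ny)\log\lambda+O(1)$ for bounded $j$ and $y$, and $q_j=1/p_{j+1}$. So, if $R$ is large enough, the $j$-th chart defines a holomorphic map $\phi_j$ near the piece
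$$j-\frac1{\log\lambda}\le ny\le j+1+\frac1{\log\lambda}.$$

Let $\Phi_\lambda$ be given by \eqref{eq:interpolation}, with cut-off functions depending continuously on $\lambda$. By \eqref{eq:cycle}, the maps $f_j$ and the functions $\phi_j^*\Omega/\Omega_0-1$ are $O(1/\lambda)$, together with their derivatives in $(z,\xi)$. The derivatives of $z$ and of the cut-off functions along the frame \eqref{eq:frame} are bounded by powers of $\log\lambda$. Hence, read in the logarithmic coordinates of the charts, $\Phi_\lambda$ is uniformly $\mathcal C^1$-close to the identity, and it is an admissible embedding for large $\lambda$. Moreover $A-1$, $B$ and $D$ are $O(\lambda^{-1}(\log\lambda)^k)$ in $\mathcal C^4$ for some $k$.

The ratio of the periods of $\Phi_\lambda^*\Omega$ on $F$ and $G$ does not depend on $\lambda$, by homotopy invariance. By \eqref{eq:FG} it tends to $-\kappa_2/2\pi$, so it is real. Proposition \ref{prop:local} applies again.
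\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As $C^2=0$, each of the two conditions implies that $-K_X$ has degree zero on every component of $C$. In particular $C$ contains none of the nine exceptional curves. So it is the strict transform of a cubic which has multiplicity one at the nine points. Each component of this cubic passes through one of the points, so the cubic is reduced and isomorphic to $C$. It is either smooth, or a cycle, or simply connected. In the last case it has a cusp, a tacnode or an ordinary triple point.

Assume that $-K_X$ is semipositive. Then the curvature vanishes along $C$, so a local weight $\varphi$ of the metric is harmonic on the normalization of each branch of $C$. After changing the holomorphic frame, we may assume that $\varphi$ vanishes to second order at a given point of $C$. On each normalized branch we then have $\varphi=\re g$, where $g$ is holomorphic and vanishes to second order. For nodes and for the three singularities above, such a collection of functions belongs to the conductor, so it defines a holomorphic function on $C$. Therefore $-K_X|_C$ has local holomorphic frames of norm one, and it is unitary flat.

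Conversely, assume that $-K_X|_C$ is unitary flat. If $C$ is simply connected then this bundle is trivial. Since $H^1(X,\mathcal O_X)=0$, the system $|-K_X|$ is then a base point free pencil. We pull back a semipositive metric on $\mathcal O_{\pr^1}(1)$ which is flat near the image of $C$.

Otherwise, Proposition \ref{prop:dilation} and Lemma \ref{lemma:collar} give a non-zero smooth foliated cycle $T$ whose support is disjoint from $C$. Its class satisfies
$$\{T\}^2=\{T\}\cdot\{C\}=\{C\}^2=0.$$
By the Hodge index theorem $\{T\}$ is a multiple of $\{C\}=c_1(X)$, and the factor is positive because both currents have positive mass. By the $\del\bar\del$-lemma, a positive multiple of $T$ is the curvature form of a smooth metric on $-K_X$.

The last assertion follows because every line bundle of degree zero on a smooth compact curve is unitary flat.
\end{proof}

\section{Applications}\label{sec:applications}

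\subsection{The complement of the cubic}

\begin{proof}[Proof of Corollary \ref{cor:stein}]
Take a flat collar in $X\setminus C$. A holomorphic function on $X\setminus C$ is bounded on each leaf, hence constant on it by Liouville's theorem. So $X\setminus C$ is not Stein.

Suppose that some leaf $E$ is compact. Then $E^2=E\cdot C=0$. By the Hodge index theorem, and since $X$ is rational, a positive multiple of $C$ is linearly equivalent to a multiple of $E$. As $E\cap C=\varnothing$, the bundle $N_C$ is torsion. Thus, if $N_C$ is not torsion, every leaf is dense in a real hypersurface. A holomorphic function which is constant on such a leaf is constant.
\end{proof}

\subsection{Foliated cycles on K3 surfaces}

Let $\Lambda$ be the K3 lattice, of signature $(3,19)$, and let $\mathcal D$ be the space of oriented positive planes in $\Lambda\otimes\R$. The period of a marked K3 surface is the plane spanned by the real and imaginary parts of $\{\Omega\}$. We use the following standard facts, see \cite{huybrechts}.
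\begin{itemize}
\item The period map of the universal deformation is a local isomorphism.
\item K3 surfaces whose periods lie in one $O(\Lambda)$-orbit are isomorphic.
\item Primitive vectors of $\Lambda$ with the same square lie in one $O(\Lambda)$-orbit.
\item A K3 surface has an elliptic fibration if it has Picard number $20$ or contains a smooth curve of genus one.
\end{itemize}

\begin{lemma}\label{lemma:orbits}
Let $P\in\mathcal D$.
\begin{enumerate}
\item If $P\cap\Lambda=0$, the $O(\Lambda)$-orbit of $P$ is dense in $\mathcal D$.
\item If $P\cap\Lambda=\Z v$ with $v\neq0$, the orbit of $P$ under the stabilizer $\Gamma_v$ of $v$ is dense in $\{P'\in\mathcal D: v\in P'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements come from \cite{verbitsky} and its erratum. We recall why (2) holds in the form stated. The oriented planes containing $v$ correspond to the vectors $e\in v^\perp\otimes\R$ with $e^2=1$. The group $SO_0(2,19)$ acts transitively on these vectors and meets $\Gamma_v$ in a lattice. The connected stabilizer $H=SO_0(1,19)$ of $e$ is a maximal connected subgroup, and it is generated by unipotent elements. By Ratner's orbit closure theorem \cite{ratner}, the orbit $\Gamma_v\, e$ is dense unless $H\cap\Gamma_v$ is a lattice in $H$. In the latter case Borel's density theorem shows that $\R e$ is the fixed space of $H\cap\Gamma_v$ in $v^\perp\otimes\R$. This line is then rational, contrary to the assumption.
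\end{proof}

\begin{lemma}\label{lemma:deformation}
Let $X_0$ be a K3 surface which contains, holomorphically, a model $V_{4r}$ with $\kappa=0$ on which its $2$-form equals $\Omega_0$. Let $X_s$ be a sufficiently small deformation of $X_0$, with $2$-form $\Omega_s$. In type II, assume that the periods of $\Omega_s$ on the classes of $F$ and $G$ have real ratio. Then $X_s$ contains a flat collar.
\end{lemma}

\begin{proof}
Let $\mathcal X\to S$ be the universal deformation, and let $\Omega_s$ depend holomorphically on $s$. Cover the circle by three arcs $(y',y'')$. The functions $p=e^{2\pi iz}$ and $w=e^\zeta$ identify the piece $\{y'<y<y''\}$ with the domain
$$\big|\log|w|\big|<4r,\qquad -2\pi y''\im\tau<\log|p|<-2\pi y'\im\tau.$$
This domain is Stein because $\im\tau$ is a harmonic function of $w$. So $p$ and $w$ extend to a Stein neighborhood of the piece in $\mathcal X$. Together with the projection to $S$, they form a chart near any compact part of the piece.

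This gives holomorphic maps $\phi_{j,s}$ from slightly smaller pieces to $X_s$. They depend holomorphically on $s$ and are the inclusions for $s=0$. By \eqref{eq:interpolation} we obtain maps $\Phi_s:\overline V_{3r}\to X_s$ which depend smoothly on $s$, with $\Phi_0$ the inclusion. For small $s$ they are admissible embeddings and satisfy the hypotheses of Proposition \ref{prop:local}.
\end{proof}

The next lemma supplies a starting point for each family of periods in Lemma \ref{lemma:orbits}(2).

\begin{lemma}\label{lemma:inose}
For every integer $d\geq1$ there is a K3 surface $X_0$ as in Lemma \ref{lemma:deformation}, with a model of type II, whose period contains a primitive class $v\in\Lambda$ such that $v^2=2d$ and $v\cdot F=v\cdot G=0$.
\end{lemma}

\begin{proof}
Let $J=j/1728$ be the modular invariant and let $k$ be a large integer. Put $J_1=J(i\sqrt{k/d})$ and $J_2=J(i\sqrt{kd})$. Define $\alpha,\beta>0$ by $\alpha^3=J_1J_2$ and $\beta^2=(J_1-1)(J_2-1)$. By theorems of Shioda--Inose and Inose \cite{SI,inose} (see also \cite{schutt}), the elliptic K3 surface $X_0$ with equation
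$$\mathsf y^2=\mathsf x^3-3\alpha t^4\mathsf x+t^5(t^2-2\beta t+1)$$
has transcendental lattice $\mathrm{diag}(2d,2k)$. So its period contains a primitive class $v$ with $v^2=2d$.

Substitute $\alpha^{1/2}t^2\mathsf x$ for $\mathsf x$ and $\alpha^{3/4}t^3\mathsf y$ for $\mathsf y$, and then $\alpha^{3/2}t$ for $t$. The equation becomes
$$\mathsf y^2=\mathsf x^3-3\mathsf x-2+\sigma_k(t),\qquad \sigma_k(t)=t+\frac1{\alpha^3t}+2-\frac{2\beta}{\alpha^{3/2}},$$
and $\Omega$ is a multiple of $\frac{d\mathsf x}{\mathsf y}\wedge\frac{dt}t$. As $k\to\infty$ we have $J_1,J_2\to\infty$. Hence $\sigma_k(t)\to t$ locally uniformly on $\C^*$.

The curve $\mathsf y^2=\mathsf x^3-3\mathsf x-2+\sigma$ has a node for $\sigma=0$, where its discriminant has a simple zero. For small $\sigma\ne0$ the period lattice of $d\mathsf x/\mathsf y$ is therefore $\varpi(\sigma)(\Z+\tau\Z)$. Here $\varpi$ is holomorphic and non-zero at $0$, and $e^{2\pi i\tau}$ is a local coordinate vanishing at $0$. On a fixed annulus close to $t=0$, define $\zeta$ by
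$$d\zeta=\mathrm{const}\cdot\varpi(\sigma_k(t))\,\frac{dt}t,$$
with the constant chosen so that $d\zeta$ has period $2\pi i$. In the limit $k\to\infty$ the function $e^\zeta$ is a local coordinate at $t=0$. Given $r$, we can thus choose first the annulus and then $k$ so that $X_0$ contains a model $V_{4r}$ with $n=1$, $\kappa=0$ and $\im\tau\geq1$. On this model $\Omega$ is a multiple of $\Omega_0$.

We have $|\int_G\Omega_0|=2\pi$ and $\int_{V_{4r}}\Omega_0\wedge\overline\Omega_0=4\int\im\tau\geq64\pi r$. Normalize $\Omega$ for a moment by $\re\{\Omega\}=v$, so that $\int_{X_0}\Omega\wedge\overline\Omega=4d$. Then
$$|v\cdot G|^2\le\Big|\int_G\Omega\Big|^2\le\frac{4\pi^2}{64\pi r}\cdot4d=\frac{\pi d}{4r}.$$
For $r=d$ this forces the integer $v\cdot G$ to vanish. Finally, $v\cdot F=0$ because $F$ is a complex curve in $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
A compact leaf of a flat collar is a smooth curve of genus one, so it can only occur when $X$ has an elliptic fibration. By Lemma \ref{lemma:collar} it is therefore enough to find a flat collar in $X$. Let $P$ be the period of $X$ for some marking. We distinguish cases according to the rank of $P\cap\Lambda$.

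\textit{Rank $0$.} Let $X_0$ be the Kummer surface of a product $E\times E'$ of elliptic curves. Take a flat cylinder $Z\subset E'$ disjoint from $-Z$. Then $E\times Z$ embeds in $X_0$ as a model of type I with $\kappa=0$. By Lemma \ref{lemma:orbits}(1), the surface $X$ is isomorphic to arbitrarily small deformations of $X_0$. We conclude by Lemma \ref{lemma:deformation}.

\textit{Rank $1$.} Write $P\cap\Lambda=\Z v$ and $v^2=2d$. Take $X_0$ from Lemma \ref{lemma:inose}, marked so that its distinguished class is $v$. By Lemma \ref{lemma:orbits}(2), the surface $X$ is isomorphic to arbitrarily small deformations $X_s$ of $X_0$ whose period contains $v$. Multiply $\Omega_s$ by a constant so that $\re\{\Omega_s\}=v$. Its periods on $F$ and $G$ are then both purely imaginary, and the second one is non-zero. Their ratio is real, so Lemma \ref{lemma:deformation} applies.

\textit{Rank $2$.} In this case $X$ has Picard number $20$, hence an elliptic fibration. Let $t$ be a coordinate on the base centered at a regular value. The preimage of a small round annulus around $t=0$ is a flat collar, with $\xi=\log t$ up to an additive constant.
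\end{proof}

\begin{thebibliography}{99}

\bibitem{ahlfors} L.~V. Ahlfors, \textit{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem{arnold} V.~I. Arnol'd, Bifurcations of invariant manifolds of differential equations and normal forms in neighborhoods of elliptic curves, \textit{Funct. Anal. Appl.} 10 (1976).

\bibitem{brunella} M. Brunella, On K\"ahler surfaces with semipositive Ricci curvature, \textit{Riv. Mat. Univ. Parma} 1 (2010).

\bibitem{DPS} J.-P. Demailly, T. Peternell and M. Schneider, Compact K\"ahler manifolds with Hermitian semipositive anticanonical bundle, \textit{Compositio Math.} 101 (1996).

\bibitem{DS} T.-C. Dinh and N. Sibony, Density of positive closed currents, a theory of non-generic intersections, \textit{J. Algebraic Geom.} 27 (2018).

\bibitem{HM} S. Hurder and Y. Mitsumatsu, The intersection product of transverse invariant measures, \textit{Indiana Univ. Math. J.} 40 (1991).

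\bibitem{huybrechts} D. Huybrechts, \textit{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{inose} H. Inose, Defining equations of singular K3 surfaces and a notion of isogeny, in \textit{Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977)}, Kinokuniya, 1978.

\bibitem{kaufmann} L. Kaufmann, Self-intersection of foliated cycles on complex manifolds, \textit{Internat. J. Math.} 28 (2017).

\bibitem{koike-nodes} T. Koike, Ueda theory for compact curves with nodes, \textit{Indiana Univ. Math. J.} 66 (2017).

\bibitem{koike-foliation} T. Koike, Holomorphic foliation associated with a semi-positive class of numerical dimension one, arXiv preprint, 2021.

\bibitem{KU1} T. Koike and T. Uehara, A gluing construction of K3 surfaces, arXiv preprint, 2019.

\bibitem{KU2} T. Koike and T. Uehara, A gluing construction of projective K3 surfaces, \textit{\'Epijournal G\'eom. Alg\'ebrique} 6 (2022).

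\bibitem{lequen} F. Lequen, Presque toute surface K3 contient une infinit\'e d'hypersurfaces Levi-plates lin\'eaires, \textit{J. \'Ec. polytech. Math.} 10 (2023).

\bibitem{ratner} M. Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, \textit{Duke Math. J.} 63 (1991).

\bibitem{schutt} M. Sch\"utt, Fields of definition of singular K3 surfaces, \textit{Commun. Number Theory Phys.} 1 (2007).

\bibitem{SI} T. Shioda and H. Inose, On singular K3 surfaces, in \textit{Complex analysis and algebraic geometry}, Iwanami Shoten, 1977.

\bibitem{siu} Y.-T. Siu, Every Stein subvariety admits a Stein neighborhood, \textit{Invent. Math.} 38 (1976).

\bibitem{ueda} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, \textit{J. Math. Kyoto Univ.} 22 (1983).

\bibitem{verbitsky} M. Verbitsky, Ergodic complex structures on hyperk\"ahler manifolds, \textit{Acta Math.} 215 (2015); erratum, arXiv:1708.05802.

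\end{thebibliography}

\end{document}
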